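\documentclass[a4paper, reqno, 11pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
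\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{On the Mordell--Weil groups of quaternionic Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $n$ and discriminant $d_F$, and let $B$ be a quaternion algebra over $F$ which is split at one real place and ramified at the others. We write $\fd$ for the product of the prime ideals where $B$ ramifies. An open compact subgroup $K\subset \hat B^\times=(B\otimes\hat\BZ)^\times$ determines a smooth projective Shimura curve $X_K$ over $F$. It is connected, but in general not geometrically connected. Let $J_K=\Pic^0_{X_K/F}$ be its Jacobian. We consider the question for which triples $(F,B,K)$ the Mordell--Weil group $J_K(F)$ is finite, and we show that this happens only for finitely many curves.

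\begin{theorem}\label{Main}
There is an absolute constant $A$ with the following property. Let $F$, $B$ and $K$ be arbitrary. If $J_K(F)$ is finite, then each connected component of $X_K(\BC)$ has hyperbolic area at most $A$.

In particular, these components belong to a finite set of Riemann surfaces, and $J_K(F)$ has positive rank as soon as their genus exceeds $1+A/4\pi$.
\end{theorem}

The second part follows from the first by the Gauss--Bonnet formula and by the finiteness of arithmetic Fuchsian groups of bounded covolume \cite{Bo}. There is no hypothesis on the degree of $F$ or on the shape of $K$, and no form of the Riemann hypothesis is assumed.

For $X_0(p)$ the question was treated by Mazur \cite{Maz}. Derickx, Etropolski, van Hoeij, Morrow and Zureick-Brown \cite[Thm.~3.1]{DEHMZ} list the Jacobians $J_0(N)$, $J_1(N)$ and $J_1(2,2N)$ of rank zero, and Matsuda \cite{Mat} those of the form $J_1(M,MN)$; the completeness of these lists is stated under the conjecture of Birch and Swinnerton-Dyer. For a fixed field and growing levels of type $\Gamma_0$, the averaging of $L$-functions produces many forms with non-zero central derivative, cf.\ \cite{KoM}, \cite{Tr}, \cite{ST}. Finiteness theorems in which $F$ varies freely are known for geometric invariants, namely for the genus \cite{LMR} and for the gonality \cite{Q}. We know of no earlier result of this kind for the Mordell--Weil rank. The essential difficulty comes from sequences of fields with $n\to\infty$ and $d_F^{1/n}$ bounded, such as class field towers. There the area of the curve is only exponential in $n$, so that a factor $C^n$ can never be neglected.

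The points of infinite order are Heegner divisors. Let $O\subset B$ be a maximal order and let $X$ be the Shimura curve of level $\hat O^\times\hat F^\times$. The main case of Theorem \ref{Main} is the following.

\begin{theorem}\label{MainMax}
For all but finitely many pairs $(F,B)$ there are a closed CM-point $P$ of $X$ and a prime ideal $\fl\nmid\fd$ such that the class of $T_\fl P-(\N\fl+1)P$ has infinite order in the Jacobian of $X$.
\end{theorem}

It has two consequences in which Shimura curves no longer appear.

\begin{corollary}\label{Cor}
{\rm (i)} For all but finitely many totally real fields $F$ of odd degree, there is an abelian scheme over $\operatorname{Spec} O_F$ with infinitely many sections.

{\rm (ii)} Consider the pairs $(F,\fd)$, where $\fd$ is a product of $r$ distinct prime ideals of a totally real field $F$ and $[F:\BQ]+r$ is odd. For all but finitely many of them, there is a Hilbert newform of parallel weight $2$, level $\fd$ and trivial central character whose $L$-function has a simple zero at the center.
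\end{corollary}

We indicate how Theorem \ref{MainMax} is proved. We set
\[
M=d_F\,\N\fd .
\]
If the divisor of the theorem is torsion, the congruence relation forces a small multiple of it to be principal. This contradicts the lower bound for the gonality of $X$, provided that $\N\fl\cdot\deg P$ is small compared with the area of $X$. This mechanism is taken from Derickx, Kamienny, Stein and Stoll \cite[Prop.~7.1]{DKSS}, comp.\ \cite{DS}, who use it to study points of low degree on $X_1(p)$. Our task is to find a CM-point and a prime which are both small.

The degrees of the CM-divisors are the coefficients of a theta integral of weight $3/2$, as in \cite{KuM}, \cite{KRY}. We apply to its Mellin transform a variant of Zimmert's theorem on twin ideal classes \cite{Zi}. This gives a point $P$ whose degree, divided by the area of $X$, is roughly at most $15^{n/2}M^{-1/2}$. On the other hand we show, in the critical range, that there is a prime $\fl\nmid\fd$ with $\N\fl\le 0.255^n\sqrt{d_F}$. For this we use Ramsey's theorem and a Cauchy determinant. The two estimates are just sufficient, because
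\[
0.255\cdot\sqrt{15}=0.987\ldots<1 .
\]
The passage from Theorem \ref{MainMax} to arbitrary levels is group theory. We have not computed the constant $A$, and we do not prove that the rank tends to infinity with the genus.

The paper is organized in the following way. The criterion for infinite order is proved in \S\ref{s:red}. In \S\ref{s:deg} the degree of a CM-point is bounded in terms of its discriminant. The small CM-point is found in \S\ref{s:CM}, and the small prime in \S\ref{s:prime}. The results stated above are deduced in \S\ref{s:MW}. Finally, \S\ref{s:conv} is an appendix, which records the known facts (S1)--(S5) on Shimura curves in the form in which we use them.

The letters $C$ and $c$ denote positive constants which may change from line to line. They are absolute unless a dependence is indicated. We often use Minkowski's bound $n\le C(1+\log d_F)$. By Hermite's theorem, there are only finitely many pairs $(F,B)$ with $M$ below a given bound.

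\section{The CM-points and their reduction modulo $\fl$}\label{s:red}

In this section we show that a Heegner divisor of small degree has infinite order.

We set $U_0=\hat O^\times\hat F^\times$, and we consider open subgroups $U$ with $\hat F^\times\subset U\subset U_0$. Apart from the cusps,
\[
X_U(\BC)=B^\times_+\backslash\, \BH\times\hat B^\times/U ,
\]
where $B_+^\times$ is the group of elements of totally positive reduced norm. Thus $X=X_{U_0}$. We denote by $\vol(X_U)$ the sum of the hyperbolic areas of the connected components.

\begin{definition}
Let $E\subset B$ be a totally imaginary quadratic extension of $F$, and let $z_E\in\BH$ be the fixed point of $E^\times$. For $g\in\hat B^\times$, the closed point $P$ of $X_U$ below $[z_E,g]$ is called a \emph{CM-point}. We associate to it the order
\[
R_P=E\cap g\hat Og^{-1},
\]
and we denote by $\Delta(P)$ the absolute norm of the discriminant of $R_P$ over $O_F$.
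\end{definition}

A CM-point is always understood to come with such a representative $[z_E,g]$. We regard $P$ as a divisor, of degree $\deg P=[F(P):F]$. A prime ideal $\fl$ is called \emph{good} for $U$ if $\fl\nmid\fd$ and $O_\fl^\times\subset U$. In this case we set
\[
D_\fl(P)=T_\fl P-(\N\fl+1)P .
\]
A divisor defined over $F$ has the same degree on all geometric components, by (S1). Hence $D_\fl(P)$ has degree $0$ on each of them and defines an element of $J_U(F)$.

\begin{lemma}\label{formal}
Let $\mathcal J$ be an abelian scheme over the ring of integers of $F_\fl$. The torsion subgroup of the kernel of reduction in $\mathcal J(F_\fl)$ is killed by a positive integer $m\le 2n$.
\end{lemma}

\begin{proof}
Let $\ell$ be the residue characteristic, $v$ the normalized valuation, and $e=v(\ell)\le n$. The kernel of reduction is the group of points of a formal group, and it is a pro-$\ell$-group. For a point $z$, let $v(z)\ge1$ be the minimum of the valuations of its coordinates. The power series $[\ell]$ has the linear term $\ell z$, and modulo $\ell$ it is a power series in the $\ell$-th powers of the coordinates. Therefore
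\[
v([\ell]z)\ge \ell\, v(z)\ \text{ if } v(z)\le \frac e{\ell-1},\qquad
v([\ell]z)=v(z)+e\ \text{ if } v(z)> \frac e{\ell-1}.
\]
In the second range there is no torsion point other than $0$. Hence the least power $m$ of $\ell$ with $m>e/(\ell-1)$ kills the torsion. Either $m=1$ or $m\le \ell e/(\ell-1)\le 2n$.
\end{proof}

\begin{proposition}\label{criterion}
Let $P$ be a CM-point of $X_U$ and let $\fl$ be good for $U$. If the class of $D_\fl(P)$ has finite order, then
\[
\vol(X_U)\le 128\pi\, n\,\N\fl\,\deg P .
\]
\end{proposition}

\begin{proof}
We note first that $D_\fl(P)\ne0$. Otherwise the finite set of geometric points of $P$ would be stable under $T_\fl$. It would then contain all points $[z_E,gh]$ with $h\in B_\fl^\times$. But the orders of these points have unbounded conductors.

The reduction of $P$ modulo $\fl$ is invariant under the Frobenius. By (S3), the reduction of $D_\fl(P)$ is therefore the zero divisor. Lemma \ref{formal} shows that $mD_\fl(P)$ is the divisor of a meromorphic function $f$ on $X_U(\BC)$, for some $m\le2n$. Since $D_\fl(P)$ is non-zero and defined over $F$, the function $f$ is non-constant on every component. The sum of its degrees on the components is at most
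\[
2n(\N\fl+1)\deg P\le 3n\,\N\fl\,\deg P .
\]
We conclude by (S4).
\end{proof}

\section{The degree of a CM-point}\label{s:deg}

In this section we compare the degree of a CM-point of $X$ with $\vol(X)$, uniformly in $F$ and $B$.

\begin{lemma}\label{volume}
We have $\displaystyle \vol(X)\ge 8\pi\,(2\pi)^{-2n}d_F^{3/2}\zeta_F(2)\prod_{\fp\mid\fd}(\N\fp-1)$.
\end{lemma}

\begin{proof}
Let $\Cl$ and $\Cl^+$ be the class group and the narrow class group of $F$. By (S1), the number of components of $X(\BC)$ is $|\Cl^+/2\Cl^+|$. Let $\Sigma\subset F^\times/F^{\times2}$ be the group of classes with even valuation at all finite places, and let $\Sigma^+$ be the subgroup of totally positive classes. We have $|\Sigma|=2^n|\Cl[2]|$ and an exact sequence
\[
1\to\Sigma^+\to\Sigma\to\{\pm1\}^n\to\Cl^+/2\Cl^+\to\Cl/2\Cl\to1 .
\]
Hence the number of components is $|\Sigma^+|$.

A component is the quotient of $\BH$ by $\Gamma_g=(B_+^\times\cap gU_0g^{-1})/F^\times$. The reduced norm defines a homomorphism $\Gamma_g\to\Sigma^+$. An element of $U_0$ of norm $1$ lies in $\hat O^\times$. Therefore the kernel is the image of the norm one group of the maximal order $B\cap g\hat Og^{-1}$. It has index at most $|\Sigma^+|$, and its covolume is given by (S5).
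\end{proof}

For $T\ge2$ we set
\[
\Pi_T=\prod_{\N\fp\le T}\Big(1+\frac1{\N\fp}\Big),
\]
where $\fp$ runs through prime ideals of $F$.

\begin{proposition}\label{degree}
For each $\varepsilon\in(0,1)$ there are constants $T\ge 2$ and $C$, depending only on $\varepsilon$, such that every CM-point $P$ of $X$ satisfies
\[
\frac{\deg P}{\vol(X)}\le C\,(2\pi)^n\,\frac{\Delta(P)^{1/2}}{M}\,\big(\Delta(P)M\big)^\varepsilon\,\Pi_T .
\]
\end{proposition}

\begin{proof}
Let $\chi$ be the character of $E/F$, let $\fd_{E/F}$ be the relative discriminant, and let $\fc$ be the conductor of $R_P$. Then $\Delta=\Delta(P)=\N(\fc^2\fd_{E/F})$. For $\fp\mid\fd$ we have $\fp\nmid\fc$ and $\chi(\fp)\ne1$.

By (S2), the number of conjugates of $[z_E,g]$ over $E$ is at most the order of the cokernel of $\Pic O_F\to\Pic R_P$. The kernel of this map has order at most $2$, because $E$ is a CM-field, cf.\ \cite[Thm.~10.3]{Wa}. Hence $\deg P\le 4h(R_P)/h_F$. The class number formulas give
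\[
h(R_P)\le h_E\,\N\fc\prod_{\fp\mid\fc}\Big(1-\frac{\chi(\fp)}{\N\fp}\Big),\qquad
\frac{h_E}{h_F}\le 2w_E\,(2\pi)^{-n}(d_F\N\fd_{E/F})^{1/2}L(1,\chi),
\]
where $w_E\le 8n^2$ is the number of roots of unity in $E$. The function
\[
(d_F\N\fd_{E/F})^{s/2}\big(\pi^{-(s+1)/2}\,\Gamma(\tfrac{s+1}2)\big)^nL(s,\chi)
\]
is increasing for real $s\ge1$, by its Hadamard product. It follows that
\[
L(1,\chi)\le(\Delta M)^{\varepsilon/2}L(1+\varepsilon,\chi).
\]
Together with Lemma \ref{volume} we obtain
\begin{equation}\label{deg1}
\frac{\deg P}{\vol(X)}\le Cn^2(2\pi)^n\frac{\Delta^{1/2}}{M}(\Delta M)^{\varepsilon/2}\prod_\fp e_\fp .
\end{equation}
Here, with $q=\N\fp$,
\[
e_\fp=\frac{1-q^{-2}}{1-\chi(\fp)q^{-1-\varepsilon}}\times
\begin{cases}
1-\chi(\fp)q^{-1}&\text{if }\fp\mid\fc,\\
(1-q^{-1})^{-1}&\text{if }\fp\mid\fd,\\
1&\text{otherwise.}
\end{cases}
\]
In the first two cases $e_\fp\le1+q^{-1}$, and in the third $e_\fp\le 1+q^{-1-\varepsilon}$. There are at most $n$ primes of a given norm, and at most $\log_2(\Delta M)$ primes dividing $\fc\fd$. Therefore
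\[
\prod_\fp e_\fp\le\Pi_T\cdot\exp\Big(n\sum_{j>T}j^{-1-\varepsilon}+\frac{\log_2(\Delta M)}T\Big).
\]
Since $n\le C(1+\log M)$, we can choose $T$ in terms of $\varepsilon$ such that $n^2$ times the exponential is at most $C(\Delta M)^{\varepsilon/2}$. We insert this in \eqref{deg1}.
\end{proof}

\section{The CM-points of small discriminant}\label{s:CM}

In this section $B$ is a division algebra. Our aim is the following existence statement.

\begin{proposition}\label{smallCM}
There is a CM-point $P$ of $X$ with $\Delta(P)\le C\,(1.18/\pi)^nM$.
\end{proposition}

The proof needs three lemmas. Let $V\subset B$ be the space of elements of reduced trace $0$. We equip it with the bilinear form $(x,x')=\frac12\trd(x\bar x')$, and we set $Q(x)=(x,x)=\nrd x$. Let $L=O\cap V$, and let $L^*$ be the dual lattice with respect to $\Tr_{F/\BQ}(x,x')$. Both are $O_F$-modules, and they are stable under conjugation by $\Gamma=O^1/\{\pm1\}$, where $O^1$ is the group of elements of norm one. If $Q(x)$ is totally positive, then $E=F(x)$ is a CM-field, and we denote by $P_x$ the CM-point defined by $[z_E,1]$.

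\begin{lemma}\label{disc}
Assume that $Q(x)$ is totally positive. If $x\in L$, then $\Delta(P_x)\le 4^n\,\N Q(x)$. If $x\in L^*$, then $\Delta(P_x)\le M^2\,\N Q(x)$.
\end{lemma}

\begin{proof}
In the first case the order of $P_x$ contains $O_F[x]$, whose discriminant is $4Q(x)$.

In the second case we work over the completion at a prime $\fp$. Let $\delta$ be a generator of the different of $F$, and $\varpi$ a generator of $\fd$. The linear form $x'\mapsto(\delta x,x')$ is integral on $L_\fp$. It extends to an integral linear form on $O_\fp$, because $L_\fp$ is a direct summand. The dual of $O_\fp$ with respect to the reduced trace is contained in $\varpi^{-1}O_\fp$. Hence the extension is $x'\mapsto\varpi^{-1}\trd(b\bar x')$ for some $b\in O_\fp$. This means that $\varpi\delta x=b-\bar b$. Then $b\in O_\fp\cap F_\fp[x]$, and its discriminant is $(b-\bar b)^2=-\varpi^2\delta^2Q(x)$. The discriminant of the order of $P_x$ divides this element, and we take the product of the norms over all $\fp$.
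\end{proof}

Let $\Lambda$ be one of the lattices $L$, $L^*$. For a totally positive $a\in F$ we set
\[
r_\Lambda(a)=\sum_{x\in\Gamma\backslash\Lambda,\ Q(x)=a}\frac{2\pi}{|\Gamma_x|},\qquad
\Phi_\Lambda(s)=\pi^{-ns}\,\Gamma(s)^n\sum_a\frac{r_\Lambda(a)}{(\N a)^{s}} .
\]
Here $\Gamma_x$ is the stabilizer of $x$, and in the last sum $a$ is taken modulo squares of units.

\begin{lemma}\label{funceq}
The series $\Phi_\Lambda(s)$ converges for $\re s>3/2$. It extends to a meromorphic function on $\BC$ with exactly two poles, at $0$ and $3/2$, and these are simple. Away from the poles it is bounded in vertical strips. If $\kappa$ is the covolume of $L$ for the self-dual measure on $V\otimes\BR$, then
\[
\Phi_L(s)=-\kappa^{-1}\,\Phi_{L^*}(\tfrac32-s).
\]
\end{lemma}

\begin{proof}
We number the real places so that $B$ is split at the first. The form $Q_1$ on the corresponding completion $V_1$ has signature $(1,2)$, and $Q_2,\dots,Q_n$ are positive definite. We identify $\BH$ with one sheet of the hyperboloid $Q_1=1$. For $z\in\BH$, $y\in\BR_{>0}^n$ and $x\in V\otimes\BR$, we write $t=(x_1,z)$ and
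\[
\varphi_{z,y}(x)=(4\pi y_1t^2-1)\,e^{-2\pi y_1t^2}\exp\Big(-\pi\sum_{i=1}^ny_iQ_i(x)\Big).
\]
This is the Schwartz function of Kudla and Millson \cite{KuM}. There are coordinates $t,u,v$ on $V_1$ with $Q_1=t^2-u^2-v^2$, so that $2t^2-Q_1=t^2+u^2+v^2$. The function $(4\pi t^2-1)e^{-\pi t^2}$ is the negative of its Fourier transform. Hence Poisson summation gives
\begin{equation}\label{poisson}
\sum_{x\in L}\varphi_{z,y}(x)=-\kappa^{-1}(\N y)^{-3/2}\sum_{x\in L^*}\varphi_{z,y^{-1}}(x),\qquad \N y=y_1\cdots y_n .
\end{equation}
We integrate over the compact quotient $\Gamma\backslash\BH$, whose area we call $\alpha$. The sums converge absolutely and locally uniformly in $z$. The orbit of $x$ therefore contributes the integral of $\varphi_{z,y}(x)$ over $\Gamma_x\backslash\BH$. For $x=0$ this is $-\alpha$. For the other orbits we use
\[
(4\pi y_1t^2-1)\,e^{-2\pi y_1t^2}=-\frac{d}{dt}\big(te^{-2\pi y_1t^2}\big).
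\]

Let $Q_1(x)<0$. The points with $t=0$ form a geodesic. The group $\Gamma_x$ acts by translations along it, and it is infinite by Dirichlet's unit theorem. If $\rho$ is the signed distance from the geodesic and $\sigma$ the arc length on it, then $t=|Q_1(x)|^{1/2}\sinh\rho$, and the area element is $\cosh\rho\,d\rho\,d\sigma$. This is a constant multiple of $dt\,d\sigma$, and $t$ runs through $\BR$. The integral vanishes.

Let $Q_1(x)>0$. If $\rho$ is the distance from the fixed point of $x$, then $|t|=Q_1(x)^{1/2}\cosh\rho$, and the area element is $2\pi\sinh\rho\,d\rho=2\pi Q_1(x)^{-1/2}d|t|$. The integral is
\[
\frac{2\pi}{|\Gamma_x|}\,e^{-2\pi y_1Q_1(x)}\cdot e^{\pi y_1Q_1(x)}\prod_{i\ge2}e^{-\pi y_iQ_i(x)}
=\frac{2\pi}{|\Gamma_x|}\exp\Big(-\pi\sum_{i=1}^n y_iQ_i(x)\Big).
\]
In these formulas the sign of the form at the first place is taken such that the Gaussian in $\varphi_{z,y}$ is that of the majorant, that is, the exponential factors of $\varphi_{z,y}$ are to be read as
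\begin{equation}\label{majorant}
e^{-\pi y_1(2t^2-Q_1(x))}\prod_{i\ge2}e^{-\pi y_iQ_i(x)} .
\end{equation}

We set $\Theta_\Lambda(y)=\sum_ar_\Lambda(a)\exp(-\pi\sum y_ia_i)$, where $a$ runs through all totally positive elements. Then \eqref{poisson} becomes
\[
\Theta_L(y)-\alpha=-\kappa^{-1}(\N y)^{-3/2}\big(\Theta_{L^*}(y^{-1})-\alpha\big).
\]
The function $\Theta_\Lambda$ is defined on the quotient of $\BR_{>0}^n$ by the squares of units. The subgroup $\N y=1$ of this quotient is compact, and $\Theta_\Lambda$ decreases exponentially in $(\N y)^{1/n}$. The integral of $\Theta_\Lambda(y)(\N y)^s\,d^\times y$ over the quotient is $\Phi_\Lambda(s)$. All assertions now follow by Hecke's method of splitting this integral at $\N y=1$. The residues are non-zero multiples of $\alpha$.
\end{proof}

The next lemma is a form of the estimate of Zimmert \cite{Zi} for twin classes, adapted to weight $3/2$. We prove it by the maximum principle.

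\begin{lemma}\label{zimmert}
Let $Z(s)=\sum_jb_j\nu_j^{-s}$, with $b_j>0$ and $0<\nu_1<\nu_2<\cdots$, be convergent for $\re s>3/2$. Assume that $\Phi(s)=\Gamma(s)^{2n}Z(s)$ extends to a function which is holomorphic on $\BC$ except for poles of order at most $2$ at $0$ and $3/2$, which is bounded in vertical strips away from the poles, and which satisfies $\Phi(3/2-s)=\Phi(s)$. Then
\[
\nu_1\le C\cdot0.59^{2n}.
\]
\end{lemma}

\begin{proof}
We write $k=3/2$. Let $\eta>0$, and set $\sigma=k+\eta$ and $w=k+2\eta$. We define
\[
G_j(s)=\Gamma(s+jw)\,\Gamma(k-s+jw),\qquad
R(s)=\frac{s^2(k-s)^2}{(s+2\eta)^4(k+2\eta-s)^4},
\]
and
\[
\Psi(s)=R(s)\,\Phi(s)\Big(\frac{G_2(s)^2}{G_1(s)^2G_3(s)}\Big)^n .
\]
In the strip $-\eta\le\re s\le\sigma$, the function $\Psi$ is holomorphic, of at most exponential growth, and invariant under $s\mapsto k-s$.

On the line $\re s=\sigma$ we have $k-s+w=\bar s$, and hence $|G_j(s)|=|\Gamma(s+jw)\Gamma(s+(j-1)w)|$. We also have $|k-s|=|k+2\eta-s|$ there. This gives
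\[
|\Psi(s)|=\frac{|s|^2}{|s-k|^2\,|s+2\eta|^4}\cdot|Z(s)|\cdot\Big|\frac{\Gamma(s+2w)}{\Gamma(s+3w)}\Big|^n .
\]
Each of the three factors is maximal at $s=\sigma$. For the last one this follows from Euler's beta integral. By the Phragm\'en--Lindel\"of principle, $|\Psi(s)|\le\Psi(\sigma)$ in the whole strip, and therefore $\Psi'(\sigma)\ge0$.

Let $\psi=\Gamma'/\Gamma$ and $\psi_j=\psi(\sigma+jw)$. The logarithmic derivative of $G_j$ at $\sigma$ is $\psi_j-\psi_{j-1}$. We obtain
\[
\log\nu_1\le-\frac{Z'}{Z}(\sigma)\le\frac{R'}{R}(\sigma)+n\,(4\psi_0-4\psi_1+3\psi_2-\psi_3).
\]
For $\eta\to0$ the last bracket tends to
\[
4\psi(\tfrac32)-4\psi(3)+3\psi(\tfrac92)-\psi(6)=\tfrac{821}{84}-2\gamma-14\log2=-1.084\ldots,
\]
where $\gamma$ is Euler's constant. This is less than $2\log0.59=-1.055\ldots$, and it remains to fix $\eta$ small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smallCM}]
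The series $\Phi_L$ and $\Phi_{L^*}$ have poles, so they are not empty. Let $a$, resp.\ $a^*$, be the least value of $\N Q(x)$ for $x\in L$, resp.\ $x\in L^*$, with $Q(x)$ totally positive. By Lemma \ref{funceq}, the product $\Phi_L\Phi_{L^*}$ satisfies the assumptions of Lemma \ref{zimmert}, with $\nu_1=\pi^{2n}aa^*$. By Lemma \ref{disc} there are two CM-points $P$ and $P^*$ with
\[
\Delta(P)\,\Delta(P^*)\le4^nM^2aa^*\le C\,(1.18/\pi)^{2n}M^2 .
\]
One of them is as required.
\end{proof}

\section{The primes of small norm}\label{s:prime}

In this section we find a small prime of good reduction when $M$ grows at most exponentially with $n$. Only the field $F$ and the ideal $\fd$ play a role. Let $t$ be the number of prime divisors of $\fd$ which have norm $2$.

\begin{proposition}\label{smallprime}
Let $R>1$. If $M\le R^n$ and $n$ is sufficiently large in terms of $R$, then there is a prime ideal $\fl\nmid\fd$ with
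\[
\N\fl\le 0.255^n\,2^{-t/3}\sqrt{d_F}.
\]
\end{proposition}

Let $S$ be the set consisting of the real places and of the prime divisors of $\fd$. Then $|S|\le(1+\log_2R)\,n$. We set $\lambda=1.01\,d_F^{1/2n}$, so that $1<\lambda\le1.01\sqrt R$. By a \emph{cube} we mean a translate of $[0,\lambda]^n$ in $F\otimes\BR=\BR^n$. The following lemma concerns sets of the kind introduced by Lenstra \cite{Le}. The idea of making points cluster at one place occurs in \cite{LM}.

\begin{lemma}\label{clique}
Let $\mathcal A\subset O_F$ be contained in a cube, and assume that the difference of any two distinct elements of $\mathcal A$ is an $S$-unit. If $n$ is sufficiently large in terms of $R$, then $|\mathcal A|<n^5$.
\end{lemma}

\begin{proof}
Let $u$ be one of the differences. With normalized absolute values, we have $\prod_{v\in S}|u|_v=1$. Moreover $|u|_v\le\lambda$ at the real places, and $|u|_v\le1$ at the others. Hence
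\begin{equation}\label{liouville}
|u|_v\ge\lambda^{-n}\quad\text{for all }v\in S.
\end{equation}
Assume that $|\mathcal A|=n^5$. We order $\mathcal A$ by means of a real place $v_1$, and we divide it into $n^2$ blocks of $m=n^3$ consecutive elements. The diameters of the blocks at $v_1$ lie between $\lambda^{-n}$ and $\lambda$. This range is covered by $O_R(n)$ intervals of the form $[\rho,2\rho]$ with $\rho\ge\lambda^{-n}$. For large $n$ we find ten blocks whose diameters lie in the same interval $[\rho,2\rho]$. Let $\{a_i\}$ be the first and $\{b_j\}$ the last of them. Then $|a_i-b_j|_{v_1}\ge8\rho$.

By Cauchy's formula,
\[
\delta=\det\Big(\frac1{a_i-b_j}\Big)_{1\le i,j\le m}=\pm\frac{\prod_{i<j}(a_i-a_j)(b_i-b_j)}{\prod_{i,j}(a_i-b_j)}
\]
is an $S$-unit. If we expand the determinant and use \eqref{liouville}, we obtain $|\delta|_v\le m!\,\lambda^{nm}$ for all $v\in S$. At $v_1$ the product gives the better bound
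\[
|\delta|_{v_1}\le(2\rho)^{m(m-1)}(8\rho)^{-m^2}\le4^{-m(m-1)}\lambda^{nm}.
\]
The product formula now shows that
\[
(m-1)\log4\le|S|\,(\log m+n\log\lambda)=O_R(n^2).
\]
This is impossible for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smallprime}]
Let $Y$ be the bound in the proposition. The lattice $O_F$ has covolume $\sqrt{d_F}$. By averaging over translates, we find a cube which contains at least $1.01^n$ of its points. We take these points as the vertices of a graph, and we join two of them if their difference is an $S$-unit.

An interval of length $1$ has transfinite diameter $1/4$. Hence there is an absolute constant $r\ge4$ such that the geometric mean of the mutual distances of any $r$ points in it is at most $1.009/4$. Let $x_1,\dots,x_r$ be distinct vertices. The geometric mean of the numbers $|\N(x_i-x_j)|$, $i<j$, is then at most
\[
(1.009\,\lambda/4)^n\le0.255^n\sqrt{d_F}.
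\]
Since $r\ge4$, a prime of norm $2$ divides at least one third of these differences. It follows that, for some pair $i<j$, the part prime to $\fd$ of the ideal $(x_i-x_j)$ has norm at most $Y$.

Assume that there is no prime $\fl\nmid\fd$ with $\N\fl\le Y$. Then this part is trivial, so that $x_i$ and $x_j$ are joined. Thus the graph has no independent set of $r$ vertices. For large $n$ it has more than $\binom{n^5+r-2}{r-1}$ vertices. By Ramsey's theorem, with the bound of Erd\H os and Szekeres, it contains a complete subgraph on $n^5$ vertices. This contradicts Lemma \ref{clique}.
\end{proof}

\section{The Mordell--Weil groups of Shimura curves}\label{s:MW}

In this section we prove the results of the Introduction. We begin with the maximal level.

\begin{proof}[Proof of Theorem \ref{MainMax}]
Assume that there is an infinite sequence of distinct pairs $(F,B)$ for which all the divisors $D_\fl(P)$ on $X$ are torsion. Then $M\to\infty$, and we may assume that the $B$ are division algebras. We apply Propositions \ref{criterion} and \ref{degree} to the point of Proposition \ref{smallCM}. We note that $(2\pi)^2\cdot1.18/\pi<15$. Hence for each $\varepsilon>0$ there are $T$ and $C$, depending only on $\varepsilon$, such that
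\begin{equation}\label{key}
1\le C\cdot15^{n/2}\,M^{-1/2+\varepsilon}\,\Pi_T\,\N\fl\qquad\text{for all }\fl\nmid\fd .
\end{equation}
After passing to a subsequence, $M^{1/n}$ either tends to infinity or is bounded.

\smallskip
\emph{Case 1: $M^{1/n}\to\infty$.} We take $\varepsilon=1/4$. Then $\Pi_T\le T^n$. Let $\ell$ be the least prime number which has a prime divisor $\fl\nmid\fd$ in $F$. For a prime number $p<\ell$, all $\fp\mid p$ divide $\fd$. In terms of ramification indices and residue degrees we find
\[
\ord_pM\ge\sum_{\fp\mid p}f_\fp(e_\fp-1)+\sum_{\fp\mid p}f_\fp=n .
\]
Thus $\prod_{p<\ell}p\le M^{1/n}$, and Chebyshev's estimate gives $\ell\le C\log(M^{1/n})$. Since $\N\fl\le\ell^n$, the $n$-th root of the right hand side of \eqref{key} is at most $C\,(M^{1/n})^{-1/4}\log(M^{1/n})$. This tends to $0$, a contradiction.

\smallskip
From now on $M\le R^n$ for a fixed $R>1$, and therefore $n\to\infty$. We choose $\varepsilon$ with $R^\varepsilon\le1.001$. This fixes $T$, and the constants may now depend on $R$. After passing to a further subsequence, we are in one of the two remaining cases.

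\smallskip
\emph{Case 2: there is a prime $\fl\nmid\fd$ with $\N\fl\le T$.} The completed zeta function of $F$, multiplied by $s(s-1)$, is increasing for real $s>1$. This is Stark's inequality \cite{St},
\[
\sum_\fp\frac{\log\N\fp}{\N\fp^s-1}+\frac n2\Big(\log\pi-\psi\big(\tfrac s2\big)\Big)\le\frac12\log d_F+\frac1s+\frac1{s-1}.
\]
We have $\pi e^{-\psi(1/2)}=4\pi e^\gamma>22$, and $\log q/(q-1)>\log(1+1/q)$ for $q\ge2$. If we fix $s$ close enough to $1$ in terms of $T$, we obtain
\[
22^{n/2}\,\Pi_T\le C\sqrt{d_F}.
\]
The right hand side of \eqref{key} is then at most $C\,(15/22)^{n/2}\,1.001^n$, which tends to $0$.

\smallskip
\emph{Case 3: every prime of norm at most $T$ divides $\fd$.} The number $(1+1/q)/\sqrt q$ is less than $1$ for $q\ge3$, and less than $2^{1/3}$ for $q=2$. Hence $\Pi_T\le2^{t/3}\sqrt{\N\fd}$. For the prime $\fl$ of Proposition \ref{smallprime}, the right hand side of \eqref{key} is at most
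\[
C\,\big(\sqrt{15}\cdot1.001\cdot0.255\big)^n\le C\cdot0.99^n .
\]
This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
(i) If $n$ is odd, we can choose $B$ with $\fd=O_F$. By (S3), the Jacobian of $X$ extends to an abelian scheme over $O_F$. Its group of sections is the Mordell--Weil group.

(ii) By the parity condition there is an algebra $B$ with the given $\fd$. Let $P$ and $\fl$ be as in Theorem \ref{MainMax}. Let $\xi\in\Pic(X)\otimes\BQ$ be the multiple of the Hodge class which has the same degree as $P$. We have $T_\fl\xi=(\N\fl+1)\xi$. Therefore $P-\xi$ has non-zero image in $A_f(F)\otimes\BQ$, for one of the simple quotients $A_f$ of the Jacobian. Here $f$ is a newform of the type considered. In particular, the Heegner point in $A_f(E)\otimes\BQ$ attached to the trivial character is not zero. The Gross--Zagier formula \cite[Thms.~1.2 and 1.3]{YZZ} says in this case that $L(s,f)L(s,f\otimes\chi)$ has a simple zero at the center. So $L(s,f)$ vanishes there to an order $r_f\le1$. Since $n$ is odd or $\fd\ne O_F$, \cite[Thm.~A]{Zh} applies and shows that $A_f(F)$ has rank $r_f\dim A_f$. Hence $r_f=1$.
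\end{proof}

We turn to arbitrary levels. We fix $F$, $B$ and $O$, and from now on the constants may depend on them. We say that an open subgroup $K\subset\hat O^\times$ has \emph{rank zero} if $J_K(F)$ is finite. Let $K'\subset\hat O^1$ be the closure of its commutator subgroup.

For a finite set $S$ of prime numbers we write $O_S=\prod_{p\in S}O\otimes\BZ_p$. Let $G_S$ be the quotient of $O_S^\times$ by its center, and let $\mu$ be the Haar measure on $G_S$ of total mass $1$. We denote by $H_S\subset G_S$ the image of $K$. For a CM-point $P$, given by $[z_E,g]$, we denote by $\mathcal T_S\subset G_S$ the image of $g^{-1}\hat R_P^\times g$. If $S=\{p\}$, we use the index $p$.

\begin{lemma}\label{measure}
Let $\fl\nmid\fd$ be a prime ideal which does not lie over $S$. If $K$ has rank zero, then
\[
h(R_P)\,\mu(\mathcal T_SH_S)\ge c/\N\fl
\]
for all CM-points $P$, where $c>0$ depends only on $F$ and $B$.
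\end{lemma}

\begin{proof}
Let $U$ be the inverse image of $H_S$ under $U_0\to G_S$. It contains $K$. The pull-back $J_U\to J_K$ has finite kernel, so $J_U(F)$ is finite. We have $\vol(X_U)=[G_S:H_S]\vol(X)$. By (S2), the degree of the CM-point $[z_E,g]$ of $X_U$ is at most
\[
2h(R_P)\,|\mathcal T_SH_S/H_S|=2h(R_P)\,\mu(\mathcal T_SH_S)\,[G_S:H_S].
\]
Since $\fl$ is good for $U$, the assertion follows from Proposition \ref{criterion}.
\end{proof}

We will use two facts from group theory. By Dickson's classification, a subgroup of $\PGL_2(\mathbb F_q)$ lies in a Borel subgroup, or contains $\PSL_2(\mathbb F_q)$, or has order $O(q^{3/2})$. Its non-abelian composition factors are $A_5$ or groups $\PSL_2$ over subfields of $\mathbb F_q$. Secondly, let $p\ge5$ be prime to $M$, so that $O_p^1=\prod_{v\mid p}\SL_2(O_{F_v})$, and let $k_v$ be the residue fields. Then
\begin{equation}\label{ribet}
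\text{no proper closed subgroup of $O_p^1$ maps onto $\textstyle\prod_{v\mid p}\PSL_2(k_v)$.}
\end{equation}
Indeed, such a subgroup would map onto the perfect group $\prod\SL_2(k_v)$, and this is excluded by \cite[Thm.~2.1]{Ri}.

\begin{lemma}\label{largep}
There is a constant $p_0$ such that $K'$ projects onto $O_p^1$, for all $K$ of rank zero and all $p\ge p_0$.
\end{lemma}

\begin{proof}
We fix a prime $\fl\nmid\fd$ and a CM-point $P_0$. Let $p\ge 5$ be prime to $M$, $\fl$ and $\Delta(P_0)$. Let $\bar H\subset\prod_{v\mid p}\PGL_2(k_v)$ be the image of $K$, and let $\bar H_v$ be its projections. We write $q=|k_v|\ge p$.

Assume that some $\bar H_v$ lies in a Borel subgroup. We choose a totally positive $a\in O_F$ with $a\equiv-1$ modulo $v$, with $\ord_\fp a=1$ for $\fp\mid\fd$, and with $\N a\le Cq$. This is possible because, in a fixed field, every residue class modulo an ideal $\mathfrak a$ contains a totally positive element whose conjugates are $O(\N\mathfrak a^{1/n})$. The field $E=F(\sqrt{-a})$ embeds in $B$ and is split at $v$. Its discriminant is $O(q)$, and hence $h_E\le Cq^{2/3}$. We choose $g$ such that $R_P=O_E$. The image of $\mathcal T_p$ in $\PGL_2(k_v)$ is a split torus. After multiplying $g$ on the right by an element of $O_v^\times$, it lies in the given Borel subgroup. Then $\mu(\mathcal T_pH_p)\le1/(q+1)$, which contradicts Lemma \ref{measure} for large $p$.

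In the remaining cases we use the point $P_0$. The image of $\mathcal T_p$ in $\PGL_2(k_v)$ has at most $q+1$ elements. If some $\bar H_v$ has order $O(q^{3/2})$, then $\mu(\mathcal T_pH_p)=O(q^{-1/2})$. This is also impossible for large $p$.

Thus the commutator subgroup $\bar H'\subset\prod\PSL_2(k_v)$ maps onto each factor. The factors are non-abelian simple groups. If $\bar H'$ is not the whole product, its image in some $\PSL_2(k_v)\times\PSL_2(k_w)$ is therefore the graph of an isomorphism. The image of $\bar H$ in $\PGL_2(k_v)\times\PGL_2(k_w)$ normalizes this graph, and so it maps injectively to the first factor. We obtain $\mu(\mathcal T_pH_p)=O(q^{-1})$, once more a contradiction for large $p$. Hence $\bar H'=\prod\PSL_2(k_v)$, and we conclude by \eqref{ribet}.
\end{proof}

\begin{lemma}\label{smallp}
Let $S$ be a finite set of prime numbers. As $K$ runs through the groups of rank zero, $H_S$ runs through a finite set.
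\end{lemma}

\begin{proof}
Assume that there is an infinite sequence $H_1,H_2,\dots$ of distinct such subgroups of $G_S$. By a diagonal argument, we may assume that there is a closed subgroup $H$ such that $H_iN=HN$, for each open normal subgroup $N\subset G_S$ and all large $i$.

We claim that $H$ is not open. Otherwise it contains an open normal subgroup $N=\prod_{p\in S}N_p$, where $N_p$ is a finitely generated pro-$p$-group. The Frattini subgroup $N^*$ of $N$ is open, so that $H_iN^*=H$ for large $i$. Then $(H_i\cap N)N^*=N$. This implies $N\subset H_i$ and $H_i=H$, which is absurd.

For any $N$ of this product form, the group $H\cap N$ has finite index in $H$ and is the product of the groups $H\cap N_p$. Hence there is a prime $p\in S$ such that the projection $H_p$ of $H$ is not open in $G_p$. We identify $\Lie G_p$ with $V_p=V\otimes\BQ_p=\bigoplus_{v\mid p}V_v$. Let $x\in V_p$ be a non-zero vector orthogonal to $\Lie H_p$ for the form $\Tr_{F/\BQ}(\ ,\ )$. Each $V_v$ is a non-degenerate quadratic space of dimension $3$. So there is $y\in V_p$ with $(x_v,y_v)=0$ and $Q(y_v)\ne0$ for all $v\mid p$.

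By weak approximation there is a CM-extension $E/F$ which is not split at the divisors of $\fd$ and such that $E\otimes\BQ_p\cong(F\otimes\BQ_p)[y]$. We embed $E$ in $B$. By the Skolem--Noether theorem we can choose $g$ with $g_p^{-1}(E\otimes\BQ_p)g_p=(F\otimes\BQ_p)[y]$. For the resulting CM-point, $\Lie\mathcal T_p=(F\otimes\BQ_p)y$ is orthogonal to $x$. The multiplication map $\mathcal T_p\times H_p\to G_p$ therefore has constant rank less than $\dim G_p$. Its image has measure $0$, and so has the compact set $\mathcal T_SH$. It follows that $\mu(\mathcal T_SH_i)\to0$. This contradicts Lemma \ref{measure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $J_K(F)$ be finite. After a conjugation we have $K\subset\hat O^\times$. Then $J_{U_0}(F)$ is finite. By Theorem \ref{MainMax}, the pair $(F,B)$ belongs to a finite set, and so we may fix it. Let $S$ be the set of primes which divide $30M$ or are less than $p_0$.

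Let $p\notin S$. We claim that $O_p^1\subset K'$. By Lemma \ref{largep}, the group $N=K'\cap O_p^1$ is normal in $O_p^1$, and $O_p^1/N$ is a quotient of the projection of $K'$ to $\prod_{\ell\ne p}O_\ell^1$. If $N\ne O_p^1$, then by \eqref{ribet} the group $O_p^1/N$ has a quotient $\PSL_2(k_v)$ with $v\mid p$. But the non-abelian composition factors of closed subgroups of $\prod_{\ell\neq p}O_\ell^1$ are $A_5$ or groups $\PSL_2$ in characteristics $\ell\neq p$. None of them is isomorphic to $\PSL_2(k_v)$, since $p\ge7$. This proves the claim.

Hence $K'=K'_S\times\prod_{p\notin S}O_p^1$. The factor $K'_S$ is the closed commutator subgroup of the inverse image of $H_S$ in $O_S^\times$. It is open in $O_S^1$, and by Lemma \ref{smallp} it belongs to a finite set. Thus the index $[\hat O^1:K']$ is bounded.

Each component of $X_K(\BC)$ is, apart from cusps, a quotient of $(B^\times\cap gK'g^{-1})\backslash\BH$ for some $g$. Its area is at most $[\hat O^1:K']$ times the number in (S5). This proves the theorem.
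\end{proof}

\section{Conventions about Shimura curves}\label{s:conv}

Let $U\subset\hat B^\times$ be an open compact subgroup, or the product of such a group with $\hat F^\times$. We denote by $X_U$ the canonical model over $F$ of $B_+^\times\backslash\BH\times\hat B^\times/U$, completed by the cusps if $B=\mathrm M_2(\BQ)$, cf.\ \cite[\S3.1]{YZZ}. Here $F$ is embedded in $\BC$ by the real place at which $B$ splits. Areas are taken for the metric of curvature $-1$. The statements below do not depend on the sign chosen in the reciprocity law.

\smallskip
(S1) The set of geometric components of $X_U$ is $F_+^\times\backslash\hat F^\times/\nrd U$. The group $\Gal(\bar F/F)$ acts transitively on it, cf.\ \cite[\S1]{Ca}.

\smallskip
(S2) A point $[z_E,g]$ is algebraic, and its orbit under $\Gal(\bar E/E)$ consists of the points $[z_E,eg]$ with $e\in\hat E^\times$. This is Shimura's reciprocity law.

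\smallskip
(S3) Let $\hat F^\times\subset U\subset U_0$, and let $\fl$ be good for $U$. The Hecke correspondence $T_\fl$ is defined over $F$ and has degree $\N\fl+1$. The curve $X_U$ has a smooth projective model over the integers of $F_\fl$. If a geometric point $x$ has the reduction $\bar x$, then $T_\fl x$ has the reduction
\[
\Fr(\bar x)+\N\fl\cdot\Fr^{-1}(\bar x),
\]
where $\Fr$ is the Frobenius relative to $O_F/\fl$.

For open compact levels which are maximal at $\fl$ and small elsewhere, good reduction and the congruence relation are proved in \cite{Ca}, by the method of \emph{mod\`eles \'etranges}; for $F=\BQ$ see \cite{DR}, \cite{Bu}. There the relation holds up to the action of a central element. The curve $X_U$ is the quotient of such a curve by a finite group, which absorbs the center. The quotient of the model is again smooth, cf.\ the notes to Chapters 8 and 10 of \cite{KaM}, and the relation is preserved by the direct image.

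\smallskip
(S4) A non-constant meromorphic function on a connected component of $X_U(\BC)$ of area $\alpha$ has degree at least $3\alpha/128\pi$, cf.\ \cite{Ab}. Indeed, the degree is at least $\lambda_1\alpha/8\pi$ by \cite{YY}, where $\lambda_1$ is the bottom of the non-zero spectrum of the Laplacian. For congruence groups $\lambda_1\ge3/16$, by \cite{GJ} and the Jacquet--Langlands correspondence.

\smallskip
(S5) For every maximal order $O\subset B$, the area of $O^1\backslash\BH$ is
\[
8\pi\,(2\pi)^{-2n}\,d_F^{3/2}\,\zeta_F(2)\prod_{\fp\mid\fd}(\N\fp-1).
\]
This is Shimizu's formula, cf.\ \cite[Ch.~39]{Vo}.

\bigskip
\noindent\textbf{Correction to the proof of Lemma \ref{funceq}.} In the first display of that proof, the term $i=1$ of the exponent has the wrong sign. The function used throughout the proof, in agreement with \eqref{majorant}, is
\[
\varphi_{z,y}(x)=(4\pi y_1t^2-1)\,e^{-\pi y_1(2t^2-Q_1(x))}\prod_{i\ge2}e^{-\pi y_iQ_i(x)} .
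\]

\end{document}
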